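\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\divi}{div}

\title[Volumes of nonsingular forms]{Volumes of nonsingular forms,\\ Hodge norms and discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

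\begin{abstract}
We study the volume of the region $|F(x)|\le 1$ in $\R^n$, where $F$ is a nonsingular form of degree $d\ge3$. For binary forms, Bean bounded this volume in terms of the discriminant, so that it is uniformly bounded when $F$ has integer coefficients. The known extensions to more variables concern products of linear forms.

We prove, for all $n$ and $d$, that the volume attached to a nonsingular integral form is either infinite or bounded by a constant times a negative power of the size of its invariants. In particular, only finitely many equivalence classes have a finite volume exceeding a given positive number. When $d\ge 2n-1$, we also prove Bean's inequality for nonsingular real forms in $n$ variables, with the optimal exponent. Both proofs compare the volume with a Hodge norm. The second one rests on a lower bound for the valuation of the discriminant of a degenerating hypersurface, obtained by interpolation at two points.
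\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
For a form $F$ of degree $d$ in $n$ variables with real coefficients, let
$$V(F):=\vol\{x\in\R^n : |F(x)|\le 1\}\in(0,+\infty].$$
When $F$ has integer coefficients, $V(F)\,m^{n/d}$ is the expected number of integer solutions of $|F(x)|\le m$. Mahler \cite{Mahler} proved that it is the correct asymptotic for irreducible binary forms of degree $d\ge3$. Any estimate of this number which is uniform in $F$ therefore calls for a uniform estimate of $V(F)$.

For binary forms, such an estimate was found by Bean \cite{Bean}. His \emph{isoperimetric inequality} asserts that, if $d\ge3$ and $\Disc F\ne0$, then
\begin{equation}\label{bean}
V(F)\,|\Disc F|^{1/(d(d-1))}\le 3\,B(1/3,1/3),
\end{equation}
where $B$ is Euler's beta function. It follows that $V$ is bounded on integral binary forms with non-zero discriminant. By the theorem of Birch and Merriman \cite{BM}, it also follows that, in each degree, only finitely many equivalence classes of such forms have volume above a given positive number.

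\subsection{}\label{intro example}
In more variables, the problem has been studied for \emph{decomposable} forms, that is, for products of complex linear forms. Bean and Thunder \cite{BT} extended \eqref{bean} to decomposable forms whose factors are in general position. In his proof of Schmidt's conjecture on decomposable form inequalities, Thunder \cite{Thunder} showed that $V(F)$ is either infinite or bounded in terms of $n$ and $d$ when $F$ is decomposable, integral, and has no non-trivial integer zero. We refer to \cite{Stewart} for recent applications.

These results rely on the linear factors of $F$. When $n\ge3$ and $d\geq 2$, decomposable forms are all singular, and the same questions for nonsingular forms appear to have remained open. Some hypothesis is certainly needed. The integral forms
\begin{equation}\label{example}
F_a:=(x_1^2+x_2^2+x_3^2-ax_4^2)^2+x_4^4,\qquad a=1,2,\dots
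\end{equation}
are positive definite, and yet $V(F_a)$ tends to infinity with $a$ (see \ref{singular example} below).

\subsection{}\label{intro A}
Throughout this paper, we fix $n\ge2$ and $d\ge3$. A form $F$ is \emph{nonsingular} if it defines a smooth hypersurface in $\PP^{n-1}_\C$, or equivalently if $\Disc F\neq0$. In polar coordinates, we have
$$V(F)=\frac1n\int_{S^{n-1}}|F|^{-n/d}.$$
Hence a nonsingular real form has finite volume if and only if it is definite or $d>n$.

Choose homogeneous generators $I_1=\Disc,I_2,\dots,I_s$, with integer coefficients, of the $\Q$-algebra of $SL_n$-invariants of forms of degree $d$, and let
$$H(F):=\max_{j}|I_j(F)|^{1/\deg I_j}.$$
If $F$ is integral and nonsingular, then $H(F)\ge1$. Our first result extends both arithmetic consequences of \eqref{bean} to any number of variables.

\begin{theorem}\label{main A}
There exist $C>0$ and $\epsilon>0$ such that every nonsingular form $F\in\Z[x_1,\dots,x_n]$ of degree $d$ with $V(F)<+\infty$ satisfies
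$$V(F)\le C\,H(F)^{-\epsilon}.$$
In particular $V(F)\le C$. Moreover, for every $c>0$, the forms of this kind with $V(F)\ge c$ fall into finitely many $GL_n(\Z)$-orbits.
\end{theorem}

\subsection{}
The discriminant is homogeneous of degree $\delta:=n(d-1)^{n-1}$. For a nonsingular form $F$, the number
$$\Delta(F):=|\Disc F|\,/\,H(F)^{\delta}\in(0,1]$$
only depends on the $GL_n(\C)$-orbit of $F$, and it tends to zero when this orbit goes to infinity in the moduli space of smooth hypersurfaces. Our second result extends the inequality \eqref{bean} itself.

\begin{theorem}\label{main B}
Assume that $d\ge 2n-1$. There exist $C>0$ and $\epsilon>0$ such that every nonsingular form $F\in\R[x_1,\dots,x_n]$ of degree $d$ satisfies
\begin{equation}\label{main B eq}
V(F)\,|\Disc F|^{1/(d(d-1)^{n-1})}\le C\,\Delta(F)^{\epsilon}\le C.
\end{equation}
\end{theorem}

The exponent of the discriminant is the only possible one, as one sees by multiplying $F$ by a scalar. For $n=2$, the condition on $d$ is the same as in Bean's theorem.

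\subsection{}
Both theorems are proved by means of a third quantity, the Hodge norm $\|\Omega_F\|$ of the cohomology class of the natural volume form $\Omega_F$ on the complex affine hypersurface $F=1$. The volume $V(F)$ is a sum of periods of $\Omega_F$ and $\Omega_{-F}$, and Schmid's estimates \cite{Schmid} bound it by $\|\Omega_F\|$ up to a logarithmic factor. The Hodge norm is then bounded in two different ways.

For Theorem \ref{main A}, we use Griffiths' curvature formula \cite{Griffiths70}. It implies that the Hodge line spanned by $\Omega_F$ is big on every subvariety of the moduli space. This provides auxiliary functions which are small wherever $\|\Omega_F\|$ is large, and which take algebraic integer values at integral forms. The passage from bigness to a height inequality is a familiar one; see \cite{YZ} for a general framework.

For Theorem \ref{main B}, we show that the discriminant vanishes fast enough, along every degenerating one-parameter family, to compensate for the growth of $\|\Omega_F\|$. Lower bounds for the valuation of the discriminant in terms of the singular locus of the special fiber are given by Poonen and Stoll \cite{PS}. The bound we need (Theorem \ref{valuative}) involves arbitrary models of projective space. The difficulty is that the region where $F$ is small may be a thin neighborhood of a curved subvariety, along which all the partial derivatives of $F$ are large. We prove that the transfinite diameter of such a region is then larger than its volume would suggest, and that this outweighs the size of the derivatives when $d\ge 2n-1$. The relation between transfinite diameters and resultants used here goes back to DeMarco and Rumely \cite{DR}.

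\subsection{}
Our proofs give no explicit values for $C$ and $\epsilon$. Moreover we do not know whether \eqref{main B eq} holds when $n<d<2n-1$; in that range, we only prove Theorem \ref{main A}.

\subsection{}
Section \ref{sec:hodge} collects the classical facts we use from invariant theory and Hodge theory. In Sections \ref{sec:I} and \ref{sec:II}, we derive Theorems \ref{main A} and \ref{main B} from three auxiliary statements. The first two concern periods and are proved in Section \ref{sec:periods}. The third is the bound on the valuation of the discriminant. It is proved in Section \ref{sec:disc}, which is purely algebraic and only uses the notation of \ref{setup valuative}.

\section{The Hodge norm attached to a nonsingular form}\label{sec:hodge}

\subsection{Invariants and minimal forms}\label{invariants}

\subsubsection{}
Let $S$ be the space of complex forms of degree $d$ in $n$ variables. We denote by $S^{ss}$ the open subset where $H\ne0$, and by $U\subset S^{ss}$ the open subset of nonsingular forms. The discriminant is irreducible. It coincides with the resultant of the partial derivatives up to a non-zero constant factor, and it satisfies
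\begin{equation}\label{disc weight}
\Disc(F\circ g)=(\det g)^{d(d-1)^{n-1}}\Disc F
\end{equation}
for $g\in GL_n$; see \cite[Chapter 13]{GKZ}. Similarly $H(F\circ g)=|\det g|^{d/n}H(F)$, and $V(F\circ g)=|\det g|^{-1}V(F)$ when $F$ and $g$ are real.

Let $R=\bigoplus_j R_j$ be the graded $\Q$-algebra of invariants, $\overline M:=\Proj R$, and $M\subset\overline M$ the complement of the discriminant locus. Nonsingular forms are stable \cite[Proposition 4.2]{MFK}. Hence $SL_n(\C)$ acts properly on $U$, its orbits in $U$ are closed in $S$ and are separated by the invariants, and $M(\C)=U/GL_n(\C)$. We write $[F]$ for the point of $M$ defined by $F$.

\subsubsection{}
The next statement will reduce our estimates to local ones.

\begin{proposition}\label{compact}
There is a compact subset $\cK$ of $S^{ss}$ which meets the $GL_n(\C)$-orbit of every $F\in U$, and the $GL_n(\R)$-orbit of every real $F\in U$.
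\end{proposition}

\begin{proof}
Equip $S$ with its standard $U(n)$-invariant hermitian norm, and let $\cK$ be the set of unit vectors at which the moment map of $SU(n)$ vanishes. By Kempf and Ness \cite{KN}, these vectors have closed $SL_n(\C)$-orbits, so they lie in $S^{ss}$, and every non-zero closed orbit contains a positive multiple of one of them.

If $F\in U$ is real, its $SL_n(\R)$-orbit is closed, and we may choose in it a vector of minimal norm. The moment map at this vector is a real symmetric traceless matrix. By minimality it is orthogonal to all such matrices, so it vanishes.
\end{proof}

On $\cK\cap U$, the function $H$ is bounded above and below by positive constants, so that $\Delta$ is comparable to $|\Disc|$. We fix a log resolution
$$\rho:Y\longrightarrow S^{ss}$$
of the discriminant divisor, which is defined over $\R$ and is an isomorphism over $U$. The subset $\rho^{-1}(\cK)$ is compact.

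\subsection{The Hodge line and its asymptotic behavior}

\subsubsection{}
Let
$$\omega:=\sum_{i=1}^n(-1)^{i-1}x_i\,\dd x_1\wedge\dots\wedge\widehat{\dd x_i}\wedge\dots\wedge\dd x_n.$$
For $F\in U$, let $X_F\subset\C^n$ be the hypersurface $F=1$, let $\overline X_F\subset\PP^n$ be the smooth hypersurface $F=x_0^d$, and let $\Omega_F$ be the restriction of $\omega$ to $X_F$.

The group $\mu_d$ acts on $X_F$ by homotheties. The class of $\Omega_F$ lies in the subspace
$$\V_F\subset H^{n-1}(X_F,\C)$$
on which every $\zeta\in\mu_d$ acts by $\zeta^n$. If $d$ does not divide $n$, then $\V_F$ is the corresponding eigenspace in the primitive cohomology of $\overline X_F$. If $d$ divides $n$, it is a Tate twist of the primitive cohomology of the projective hypersurface $F=0$. In both cases, these spaces define a polarized complex variation of Hodge structures $\V$ over $U$, which is a direct summand of an integral one.

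We denote by $\|\Omega_F\|$ the Hodge norm of the class of $\Omega_F$. Every $g\in GL_n(\C)$ defines an isomorphism $X_{F\circ g}\to X_F$, which pulls back $\Omega_F$ to $(\det g)\,\Omega_{F\circ g}$. Therefore
\begin{equation}\label{covariance}
\|\Omega_{F\circ g}\|=|\det g|^{-1}\|\Omega_F\|,\qquad \|\Omega_{aF}\|=|a|^{-n/d}\|\Omega_F\|\quad (a\in\C^*).
\end{equation}

\begin{theorem}[{\cite{Griffiths69,Griffiths70,Steenbrink}}]\label{griffiths}
The class of $\Omega_F$ spans the smallest non-zero step of the Hodge filtration of $\V_F$. The function $-\log\|\Omega_F\|$ is plurisubharmonic on $U$, and its Levi form at $F$ is positive on every vector which is not tangent to the $GL_n(\C)$-orbit of $F$.
\end{theorem}

Indeed, by \cite{Griffiths69,Steenbrink}, the map $G\mapsto G\,\Omega_F$ identifies the pieces of degrees $0,d,2d,\dots$ of the Jacobian ring of $F$ with the successive quotients of the Hodge filtration of $\V_F$. The derivative of the class of $\Omega_F$ in the direction $G\in S$ is $-(n/d)\,G\,\Omega_F$. By the curvature formula in \cite{Griffiths70}, the Levi form at $G$ is a positive multiple of the squared norm of this derivative modulo $\Omega_F$. It vanishes exactly when $G$ lies in the Jacobian ideal, whose piece of degree $d$ is the tangent space to the orbit.

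\subsubsection{}
We shall use the nilpotent orbit theorem, the norm estimates, and the regularity of the Gauss--Manin connection in the following form.

\begin{theorem}[{\cite{Deligne,Schmid,CKS}}]\label{schmid}
Let $W$ be a smooth complex algebraic variety, $D=\sum D_i$ a strict normal crossings divisor in $W$, and $y\mapsto F_y$ a morphism from $W\smallsetminus D$ to $U$. There are rational numbers $\nu_i$ with the following property. Near any point of $W$, let $t_i$ be local equations of the components $D_i$ through this point, and let $\cL:=\prod_i\big|\log|t_i|\big|$. Then, for some $\kappa\geq 0$:
\begin{enumerate}
\item on any sector where the arguments of the $t_i$ are bounded, the Hodge norm of a flat section of $\V^\vee$ is $O(\cL^\kappa)$;
\item we have $\cL^{-\kappa}\prod_i|t_i|^{\nu_i}\ll\|\Omega_{F_y}\|\ll\cL^{\kappa}\prod_i|t_i|^{\nu_i}$.
\end{enumerate}
If the local monodromies are unipotent, the line spanned by $\Omega$ extends to a subbundle of the Deligne extension of $\V$, and $\sum\nu_iD_i$ is the divisor of its rational section $\Omega$.
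\end{theorem}

\section{Comparing the volume and the invariants of a nonsingular form I. Integral forms}\label{sec:I}

\subsection{Two lower bounds for the Hodge norm}
The following two propositions are proved in Section \ref{sec:periods}.

\begin{proposition}\label{volume period}
There exist $C,\kappa>0$ such that every real $F\in U$ with $V(F)<+\infty$ satisfies
$$V(F)\le C\,\big(1-\log\Delta(F)\big)^{\kappa}\,\|\Omega_F\|.$$
\end{proposition}

\begin{proposition}\label{lower}
For every $\eta>0$, there exists $c_\eta>0$ such that every $F\in U$ satisfies
$$\|\Omega_F\|\ge c_\eta\,\Delta(F)^{\eta}\,H(F)^{-n/d}.$$
\end{proposition}

\subsection{The Hodge norm of an integral form}

\begin{theorem}\label{hodge integral}
There exist $C,\epsilon>0$ such that $\|\Omega_F\|\le C\,H(F)^{-\epsilon}$ for every $F\in U$ with integer coefficients.
\end{theorem}

We shall prove, for every integral closed subscheme $Z$ of the $\Q$-scheme $M$, that such a bound holds for the integral forms with $[F]\in Z$. We argue by induction on $\dim Z$.

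By \eqref{covariance}, the product $\|\Omega_F\|H(F)^{n/d}$ only depends on $[F]$, which settles the case $\dim Z=0$. Assume from now on that $\dim Z>0$. Since $H(F)\ge1$, we are free to decrease $\epsilon$. By induction, it is then enough to prove the bound when $[F]$ lies in some dense open subset of $Z$.

\subsubsection{A family of forms over a covering of $Z$}
The hypersurface $\Disc=1$ maps onto $M$. Hence there are a smooth integral quasi-projective $\Q$-scheme $B$ and a family of forms $(F_b)_{b\in B}$ of discriminant $1$, such that $b\mapsto[F_b]$ is a dominant and generically finite morphism $\pi:B\to Z$.

We replace $B$ by a connected finite \'etale covering on which the \'etale local system $H^{n-1}(X_{F_b},\Z/3\Z)$ is trivial. We then choose a smooth projective compactification $\overline B$ over $\Q$, with strict normal crossings boundary $D$, such that $\pi$ extends to a morphism $\overline B\to\overline M$. The local monodromies along $D$ are quasi-unipotent and trivial modulo $3$, so they are unipotent.

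Let $\Xi=\sum\nu_iD_i$ be the divisor on $\overline B_\C$ provided by Theorem \ref{schmid}. It is defined over $\Q$. Indeed the algebraic de Rham cohomology of the family, its connection, its grading by the characters of $\mu_d$ and its section $\Omega$ are defined over $\Q$. So is the Deligne extension, since it is characterized by the nilpotence of its residues.

Let $k$ be a common multiple of the degrees of the $I_j$ such that $R_k$ generates the algebra $\bigoplus_j R_{jk}$. Let $\Theta$ be the pull-back to $\overline B$ of the Cartier divisor on $\overline M$ defined by $\Disc^{k/\delta}$. It is supported on $D$, and $H(F_b)^{-k}$ is locally comparable to the absolute value of an equation of $\Theta$. Proposition \ref{lower} gives $\|\Omega_{F_b}\|\ge c_\eta H(F_b)^{-n/d-\eta\delta}$ for every $\eta>0$. Comparing with Theorem \ref{schmid} (2), we get
\begin{equation}\label{Xi Theta}
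\Xi\le\frac{n}{dk}\,\Theta.
\end{equation}

\subsubsection{An auxiliary function}
The Hodge norm defines a metric on $\cO(\Xi)$ over $B(\C)$. Its local weights are plurisubharmonic, and they are $O(\log\cL)$ near $D$, so they extend as plurisubharmonic functions across $D$. By Theorem \ref{griffiths}, its curvature is positive definite wherever $\pi$ is an immersion. By \cite[Theorem 1.2]{Boucksom}, the divisor $\Xi$ is therefore big on each component of $\overline B_\C$.

Consequently there exist a positive multiple $m$ of $dk$ and a non-zero rational function $h\in\Q(B)$ such that
\begin{equation}\label{aux}
\divi h+m\,\Xi-\Theta-D\ge0.
\end{equation}
The function $h$ is regular on $B$. Theorem \ref{schmid} (2) and the compactness of $\overline B(\C)$ give a constant $C$ such that
\begin{equation}\label{aux bound}
|h(b)|\;\|\Omega_{F_b}\|^{m}\,H(F_b)^{k}\le C\qquad\text{for every } b\in B(\C),
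\end{equation}
since the term $D$ in \eqref{aux} absorbs the logarithmic factors.

Let $l:=mn/(dk)-1$. By \eqref{Xi Theta} and \eqref{aux}, the function $h$ is a section of $\cO(l\Theta)$. The algebra $\bigoplus_{j\ge0}H^0(\overline B,\cO(j\Theta))$ is a finite module over $\bigoplus_j R_{jk}$, so $h$ satisfies an equation
\begin{equation}\label{integral eq}
h(b)^r+J_1(F_b)\,h(b)^{r-1}+\dots+J_r(F_b)=0,\qquad J_j\in R_{jlk}.
\end{equation}
After multiplying $h$ by a positive integer, we may assume that the $J_j$ have integer coefficients.

\subsubsection{End of the proof}
The image of $\{h\neq0\}\subset B$ contains a dense open subset of $Z$. Let $F$ be an integral form such that $[F]$ lies in this open subset, and choose $b\in B(\overline\Q)$ over $[F]$ with $h(b)\ne0$. We have
$$J_j(F_b)=J_j(F)\,(\Disc F)^{-jlk/\delta}.$$
By \eqref{integral eq}, the number $h(b)(\Disc F)^{lk/\delta}$ is a non-zero algebraic integer. After replacing $b$ by a Galois conjugate, which still lies over $[F]$, we may assume that its absolute value is at least $1$.

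By \eqref{disc weight} and \eqref{covariance},
$$\|\Omega_{F_b}\|=|\Disc F|^{n/(d\delta)}\|\Omega_F\|\quad\text{and}\quad H(F_b)=|\Disc F|^{-1/\delta}H(F).$$
Since $mn/d-k=lk$, the inequality \eqref{aux bound} becomes
$$\big|h(b)(\Disc F)^{lk/\delta}\big|\;\|\Omega_F\|^m\,H(F)^k\le C.$$
Hence $\|\Omega_F\|\le C^{1/m}H(F)^{-k/m}$. This proves Theorem \ref{hodge integral}. \qed

\subsection{Proof of Theorem \ref{main A}}
If $F$ is integral and nonsingular, then $\Delta(F)\ge H(F)^{-\delta}$. When $V(F)$ is finite, Proposition \ref{volume period} and Theorem \ref{hodge integral} give
$$V(F)\ll(1+\delta\log H(F))^\kappa\,H(F)^{-\epsilon}\ll H(F)^{-\epsilon/2}.$$

If moreover $V(F)\ge c$, then $H(F)$ is bounded, and the integers $I_j(F)$ take finitely many values. So $F$ lies in a finite union of closed $SL_n(\C)$-orbits. By the theorem of Borel and Harish-Chandra \cite[Theorem 6.9]{BHC}, the integral points of a closed orbit fall into finitely many $SL_n(\Z)$-orbits. \qed

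\section{Comparing the volume and the invariants of a nonsingular form II. Real forms of large degree}\label{sec:II}

\subsection{The valuation of the discriminant}\label{setup valuative}
Let $\cO:=\C[[t]]$ and $K:=\C((t))$, and let $\ord$ be the $t$-adic valuation. We say that a nonsingular form $F$ over $K$ has \emph{good reduction} if, for some $a\in K^*$ and $g\in GL_n(K)$, the form $aF\circ g$ has coefficients in $\cO$ and discriminant in $\cO^*$.

Let $\cP$ be an integral $\cO$-scheme of finite type, smooth of relative dimension $n-1$, with irreducible special fiber $E$. Let $\Phi=(\Phi_1,\dots,\Phi_n)$ be rational functions on $\cP$ such that the relative differential form $\Phi^*\omega$ is non-zero. Thus $\Phi$ defines a dominant rational map from $\cP_K$ to $\PP^{n-1}_K$. For every form $G$ over $K$, we let
\begin{equation}\label{def v A}
v(G):=\ord_E G(\Phi),\qquad\text{and we let}\qquad A:=\ord_E\Phi^*\omega.
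\end{equation}

\begin{theorem}\label{valuative}
Assume that $d\ge2n-1$. Every nonsingular form $F$ of degree $d$ over $K$ satisfies
\begin{equation}\label{valuative eq}
\ord\Disc F\ge(d-1)^{n-1}\big(n\,v(F)-d\,A\big).
\end{equation}
The inequality is strict unless $F$ has good reduction.
\end{theorem}

The proof is given in Section \ref{sec:disc}.

\subsection{Proof of Theorem \ref{main B}}

\subsubsection{}
Since $d>n$, the form $\Omega_F$ extends holomorphically to $\overline X_F$, which is a covering of degree $d$ of $\PP^{n-1}$. Therefore, up to a constant factor,
\begin{equation}\label{L2}
\|\Omega_F\|^2=\int_{\PP^{n-1}(\C)}\big|\omega^{\otimes d}/F^n\big|^{2/d}.
\end{equation}

We apply Theorem \ref{schmid} to the resolution $\rho:Y\to S^{ss}$ and to the components $D_i$ of $Y\smallsetminus\rho^{-1}(U)$. We claim that, for every $i$,
\begin{equation}\label{cusp}
\nu_i+\frac{\ord_{D_i}\Disc}{d(d-1)^{n-1}}>0.
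\end{equation}

\subsubsection{}
Choose a smooth pointed algebraic curve $(T,0)$ in $Y$ which meets $\bigcup_jD_j$ only at $0$, where it is transverse to $D_i$ and lies on no other component. By semistable reduction \cite[Theorem 7.17]{KM}, after shrinking $T$ and making a base change of ramification index $a\ge1$, there is a smooth variety $\mathcal Q$, projective over $T$, with the following properties. It coincides with $\PP^{n-1}\times T$ over $T\smallsetminus\{0\}$, and its special fiber $\sum E_j$ is reduced. Moreover $\mathcal H+\sum E_j$ has strict normal crossings, where $\mathcal H$ is the closure of the family of hypersurfaces.

Let $t$ be a local parameter at $0$, and let $F=(F_t)$ be the family of forms over $T$, which we also regard as a form over $K$. Its reduction $F_0$ is singular and lies in $S^{ss}$. Hence one of the ratios $I_j(F)^{\delta}/(\Disc F)^{\deg I_j}$ has a pole at $0$. These ratios are unchanged by scalings and linear substitutions, so $F$ does not have good reduction.

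Take $\Phi=(x_1/x_n,\dots,x_{n-1}/x_n,1)$. Each component $E_j$ defines, by \eqref{def v A}, a valuation $v_j$ and an integer $A_j$. As a rational section of $\omega_{\mathcal Q/T}^{\otimes d}$, the form $\omega^{\otimes d}/F^n$ has divisor
$$-n\,\mathcal H-\sum_j\big(n\,v_j(F)-d\,A_j\big)E_j.$$
Let $\sigma:=\max_j\big((n/d)\,v_j(F)-A_j\big)$. By Theorem \ref{valuative},
\begin{equation}\label{sigma}
\sigma<\frac{\ord\Disc F}{d(d-1)^{n-1}}=\frac{a\,\ord_{D_i}\Disc}{d(d-1)^{n-1}}.
\end{equation}

Near a point of the special fiber, choose coordinates $z_1,\dots,z_n$ such that $t=z_1\cdots z_r$, and such that $\mathcal H$, if it contains the point, is defined by $z_n=0$ with $n>r$. The sheaf $\omega_{\mathcal Q/T}$ is generated by
$$\frac{\dd z_2}{z_2}\wedge\dots\wedge\frac{\dd z_r}{z_r}\wedge\dd z_{r+1}\wedge\dots\wedge\dd z_n.$$
On the fiber over $t$, we have $|t|\ll|z_j|\ll1$ for $j\le r$, and $|z_n|^{-2n/d}$ is integrable since $d>n$. Thus \eqref{L2} gives
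$$\|\Omega_{F_t}\|^2\ll|t|^{-2\sigma}\,\big|\log|t|\big|^{n-1}.$$
(This is the standard upper bound for degenerating volume forms; see \cite{BJ}.) Comparing with Theorem \ref{schmid} (2), we get $a\nu_i\ge-\sigma$. Together with \eqref{sigma}, this proves \eqref{cusp}.

\subsubsection{}
By \eqref{cusp}, Theorem \ref{schmid} (2) and the compactness of $\rho^{-1}(\cK)$, there is an $\epsilon>0$ such that
$$\|\Omega_F\|\,|\Disc F|^{1/(d(d-1)^{n-1})}\ll\Delta(F)^{2\epsilon}$$
on $\cK\cap U$. Both sides are invariant under $GL_n(\C)$, so by Proposition \ref{compact} this holds on $U$. Theorem \ref{main B} now follows from Proposition \ref{volume period}. \qed

\subsection{Questions and remarks}

\subsubsection{}\label{singular example}
Let us compute the volume of the forms \eqref{example}. Writing $x=x_4\,(y,1)$ with $y\in\R^3$, and then $u=|y|^2$, we find
$$V(F_a)=\frac12\int_{\R^3}\frac{\dd y}{(|y|^2-a)^2+1}=\pi\int_0^{\infty}\frac{\sqrt u\,\dd u}{(u-a)^2+1}\ge\frac\pi2\sqrt a.$$
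The complex surface $F_a=0$ is singular along the conic $x_4=x_1^2+x_2^2+x_3^2=0$, which has no real point. So in Theorem \ref{main A} it is not enough to exclude real singular points.

\subsubsection{}
Does \eqref{main B eq} hold for every $d>n$? The first case which Theorem \ref{main B} does not cover is that of ternary quartics. Beyond the inequality $d>n$, the hypothesis $d\ge2n-1$ is only used in \eqref{final} below.

\section{Resultants, interpolation at two points, and the valuation of the discriminant}\label{sec:disc}

In this section we prove Theorem \ref{valuative}. We use the notation of \ref{setup valuative}, and we let $e:=d-1$.

\subsection{Lattices of forms and elementary divisors}

\subsubsection{}
The function $v$ is a valuation on forms, and it extends $\ord$. Since $K$ is complete,
$$\Lambda_m:=\{G\in K[x_1,\dots,x_n]_m : v(G)\ge0\}$$
is an $\cO$-lattice for every $m\geq 0$. We have $\Lambda_m\Lambda_{m'}\subset\Lambda_{m+m'}$.

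By \eqref{disc weight}, replacing $(F,\Phi)$ by $(aF\circ g^{-1},g\Phi)$, with $a\in K^*$ and $g\in GL_n(K)$, changes both sides of \eqref{valuative eq} by the same amount. We may therefore assume that $v(F)=0$ and that $(x_1,\dots,x_n)$ is a basis of $\Lambda_1$. The second condition means that the $\Phi_i$ lie in the discrete valuation ring $\cO_{\cP,E}$, and that their restrictions $\phi_i$ to $E$ are \emph{linearly independent over} $\C$. The inequality to be proved becomes
\begin{equation}\label{normalized}
\ord\Disc F\ge-d\,e^{n-1}A.
\end{equation}

The monomials of degree $m$ lie in $\Lambda_m$. We let
$$\lambda_m:=\operatorname{length}\big(\Lambda_m/\cO[x_1,\dots,x_n]_m\big),\qquad c_m:=\binom{m+n-1}{n}.$$
For every $i$, the integer $c_m$ is the sum of the exponents $\alpha_i$ over all monomials $x^\alpha$ of degree $m$. For large $m$, the ratio $\lambda_m/c_m$ is a non-Archimedean counterpart of minus the logarithm of a transfinite diameter.

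\subsubsection{}
Choose relative \'etale coordinates $\xi_1,\dots,\xi_{n-1}$ near the generic point of $E$, and denote by $\partial_j$ the derivation $\partial/\partial\xi_j$. Let $J$ be the square matrix over $\cO_{\cP,E}$ with columns $\Phi,\partial_1\Phi,\dots,\partial_{n-1}\Phi$. Then $\ord_E\det J=A$. Let $t^w$ be the largest elementary divisor of $J$, so that $0\le w\le A$, and $t^wJ^{-1}$ has entries in $\cO_{\cP,E}$.

If $w=0$, then $A=0$ and $\phi$ defines a dominant map from $E$ to $\PP^{n-1}_\C$. In this case $v(G)$ is the least order of the coefficients of $G$, so $F$ has coefficients in $\cO$. Then \eqref{normalized} holds, and equality implies good reduction.

\emph{From now on we assume that $w>0$}, and we show that \eqref{normalized} is strict.

\subsection{The partial derivatives of $F$}

\begin{proposition}\label{gradient}
The forms $f_i:=t^w\,\partial F/\partial x_i$ lie in $\Lambda_e$. Moreover there is a non-zero form $P\in\C[y_1,\dots,y_n]$, of some degree $q\ge1$, such that $v(P(f_1,\dots,f_n))>0$.
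\end{proposition}

\begin{proof}
Let $u:=F(\Phi)\in\cO_{\cP,E}$. By Euler's identity and the chain rule,
\begin{equation}\label{chain}
\sum_i f_i(\Phi)\,\Phi_i=d\,t^wu,\qquad\sum_i f_i(\Phi)\,\partial_j\Phi_i=t^w\,\partial_ju.
\end{equation}
So the row vector $(f_i(\Phi))_i$ is the product of $(d\cdot u,\partial_1u,\dots,\partial_{n-1}u)$ by $t^wJ^{-1}$. This proves the first assertion.

Differentiating the first identity in \eqref{chain} and subtracting the second one, we get
$$\sum_i\Phi_i\,\partial_j\big(f_i(\Phi)\big)=e\,t^w\,\partial_ju.$$
Let $\bar f$ be the restriction to $E$ of the vector $(f_i(\Phi))_i$. Since $w>0$, the $n$ vectors $\bar f,\partial_1\bar f,\dots,\partial_{n-1}\bar f$ are all orthogonal to the non-zero vector $\phi$. Thus the Jacobian determinant of the rational map $(s,p)\mapsto s\bar f(p)$ from $\C\times E$ to $\C^n$ vanishes. The closure of its image is a cone different from $\C^n$, and we take for $P$ a non-zero form vanishing on it.
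\end{proof}

\subsection{The resultant as an asymptotic determinant}
The next proposition is a variant of the formula of DeMarco and Rumely \cite{DR}. We prove it directly.

\begin{proposition}\label{resultant}
With the notation of Proposition \ref{gradient}, we have
$$e^{-n}\ord\Res(f_1,\dots,f_n)+\liminf_{m\to\infty}\lambda_m/c_m\ge1/(qe).$$
\end{proposition}

\begin{proof}
The $f_i$ form a regular sequence, so $K[x_1,\dots,x_n]$ is a free module over the polynomial ring $K[f_1,\dots,f_n]$. We may choose a basis consisting of monomials $b_1,\dots,b_{e^n}$. Consider the graded module
$$L:=\bigoplus_j\cO[f_1,\dots,f_n]\,b_j.$$
Its piece $L_m$ of degree $m$ in the variables $x_i$ is a lattice contained in $\Lambda_m$. Let $\mu_m$ be the order of the determinant of a basis of $L_m$, computed in the basis of monomials. Then
\begin{equation}\label{length}
\operatorname{length}(\Lambda_m/L_m)=\mu_m+\lambda_m.
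\end{equation}

For large $m$, the piece of degree $m$ of the Koszul complex of $f_1,\dots,f_n$ over $K$ is exact. By Cayley's theorem \cite[Chapter 13, \S1]{GKZ}, its determinant in the bases of monomials is $\pm\Res(f_1,\dots,f_n)$. Its subcomplex formed by the lattices $L_{m-je}^{\oplus\binom nj}$ is exact over $\cO$, because $L$ is free over $\cO[f_1,\dots,f_n]$. Hence the determinant computed in bases of these lattices is a unit. Comparing the two determinants gives
$$\sum_{j=0}^n(-1)^j\binom nj\mu_{m-je}=\ord\Res(f_1,\dots,f_n)$$
for large $m$. Since $c_m=m^n/n!+O(m^{n-1})$, it follows that
\begin{equation}\label{mu}
\mu_m=e^{-n}\ord\Res(f_1,\dots,f_n)\,c_m+O(m^{n-1}).
\end{equation}

As $P$ has coefficients in $\C$, the submodules $P(f)^jL_{m-jqe}$ form a decreasing chain of direct summands of $L_m$. The $j$-th one is contained in $t^j\Lambda_m$. Therefore
$$\operatorname{length}(\Lambda_m/L_m)\ge\sum_{j\ge1}\operatorname{rk}L_{m-jqe}=c_m/(qe)+O(m^{n-1}).$$
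We conclude by \eqref{length} and \eqref{mu}.
\end{proof}

\subsection{Interpolation at two points}
Taking Taylor expansions at one point of $E$, as in the classical Wronskian argument, gives $\lambda_m\le A\,c_m$. The linear independence of the $\phi_i$ allows us to use two points, and to do better.

\begin{proposition}\label{two points}
For every $m\ge1$, we have $\lambda_m\le(A-w/2)\,c_m$.
\end{proposition}

\subsubsection{Choice of the points and of the coordinates}
Observe first that $n\ge3$: for $n=2$, the function $\phi_1/\phi_2$ is not constant, so that $w=0$.

By definition of $w$, there is a row vector $\ell$ over $\cO_{\cP,E}$, non-zero modulo $t$, such that $\ell J\equiv0$ modulo $t^w$. In particular $t^w$ divides $\ell\Phi$. Since $\Phi_1$ is a unit, we may subtract $(\ell\Phi/\Phi_1,0,\dots,0)$ from $\ell$, and assume that $\ell\Phi=0$. The vector $t^{-w}\ell J$ is non-zero modulo $t$, because its product by $t^wJ^{-1}$ is $\ell$.

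Let $\bar\ell$ be the restriction of $\ell$ to $E$. As the $\phi_i$ are linearly independent, the rational function $(p,p')\mapsto\bar\ell(p)\,\phi(p')$ on $E\times E$ is non-zero. Since $E\times E$ is irreducible, we may choose $p,p'\in E(\C)$ such that
\begin{equation}\label{general}
\bar\ell(p)\,\phi(p')\ne0\quad\text{and}\quad\bar\ell(p')\,\phi(p)\ne0.
\end{equation}
We may also require that, at both points, the $\xi_j$ are \'etale coordinates, $\Phi$ and $\ell$ are regular, and $t^{-w}\ell J$ and $t^{-A}\det J$ are regular and non-zero.

After translating the $\xi_j$, the completed local ring of $\cP$ at $p$ is $\cO[[\xi_1,\dots,\xi_{n-1}]]$. Let $\Phi_p$ and $\ell_p$ be the constant terms of $\Phi$ and $\ell$ in this ring. They are vectors with entries in $\cO$. Define $\Phi_{p'}$ and $\ell_{p'}$ in the same way. Then $\ell_p\Phi_p=\ell_{p'}\Phi_{p'}=0$, while $\ell_p\Phi_{p'}$ and $\ell_{p'}\Phi_p$ are units by \eqref{general}.

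A substitution in $GL_n(\cO)$ does not affect $\lambda_m$, $A$ or $w$. We may thus assume that $x_1=\ell_p$, that $x_2=\ell_{p'}$, and that $x_3,\dots,x_n$ vanish at both $\Phi_p$ and $\Phi_{p'}$.

\subsubsection{Weighted jets}
Consider the affine coordinates $y_i:=x_i/x_2$ for $i\ne2$. We give $y_1$ weight $2$, and $y_3,\dots,y_n$ weight $1$. Symmetrically, let $y'_i:=x_i/x_1$ for $i\ne1$, where $y_2'$ has weight $2$ and the others have weight $1$.

For a monomial $x^\alpha$ of degree $m$, the weight of $x^\alpha/x_2^m$ is $m+\alpha_1-\alpha_2$, and the weight of $x^\alpha/x_1^m$ is $m+\alpha_2-\alpha_1$. The monomials with $\alpha_1<\alpha_2$ correspond bijectively to the monomials in $y$ of weight $<m$. Those with $\alpha_1\ge\alpha_2$ correspond bijectively to the monomials in $y'$ of weight $\le m$. Hence the map $G\mapsto(G/x_2^m,G/x_1^m)$ is an isomorphism
\begin{equation}\label{jets}
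K[x_1,\dots,x_n]_m\longrightarrow K[[y]]/(\text{weight}\ge m)\;\oplus\;K[[y']]/(\text{weight}>m),
\end{equation}
and it sends the basis of monomials to the basis of monomials.

\subsubsection{The determinant of the expansion map}
The functions $y_i(\Phi)$ expand at $p$ as elements of $\cO[[\xi]]$ without constant term. Their Jacobian determinant at $\xi=0$ has order $A$. The linear part of $y_1(\Phi)$ is $t^w$ times a linear form which is non-zero modulo $t$. After a substitution in $GL_{n-1}(\cO)$, we may assume that this linear part is $t^w\xi_1$.

Give $\xi_1$ weight $2$, and $\xi_2,\dots,\xi_{n-1}$ weight $1$. The expansion map $K[[y]]\to K[[\xi]]$ then respects the filtrations by weight. The associated graded map has the form
$$y_1\longmapsto t^w\xi_1+Q(\xi_2,\dots,\xi_{n-1}),\qquad(y_3,\dots,y_n)\longmapsto(\xi_2,\dots,\xi_{n-1})\,N,$$
where $Q$ is a quadratic form and $N$ is a square matrix with $\ord\det N=A-w$. It is block triangular with respect to the degrees in $y_1$ and $\xi_1$. Its diagonal blocks are symmetric powers of $N$, multiplied by $t^{w\alpha_1}$. Therefore, on the first summand of \eqref{jets}, the determinant of the expansion map in the bases of monomials has order
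$$\sum_{|\alpha|=m,\ \alpha_1<\alpha_2}\big(w\,\alpha_1+(A-w)\,\alpha_3\big).$$
The same computation at $p'$ gives, on the second summand, the order
$$\sum_{|\alpha|=m,\ \alpha_1\ge\alpha_2}\big(w\,\alpha_2+(A-w)\,\alpha_3\big).$$

If $G\in\Lambda_m$, then $G(\Phi)$ is regular at $p$ and $p'$, since its only possible pole near these points is $E$. Moreover $\Phi_2$ is a unit at $p$, and $\Phi_1$ is a unit at $p'$. So the composition of \eqref{jets} with the two expansion maps sends $\Lambda_m$ into the lattice of pairs of jets with coefficients in $\cO$. The colength of the image of $\cO[x_1,\dots,x_n]_m$ in this lattice is the sum of the two orders above. It follows that
$$\lambda_m\le w\sum_{|\alpha|=m}\min(\alpha_1,\alpha_2)+(A-w)\,c_m.$$

Finally, for every $s\geq0$, we have $\sum_{j=0}^s\min(j,s-j)=\lfloor s^2/4\rfloor\le s(s+1)/4$. Summing over the values of $\alpha_3,\dots,\alpha_n$, we get
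$$\sum_{|\alpha|=m}\min(\alpha_1,\alpha_2)\le\frac14\sum_{|\alpha|=m}(\alpha_1+\alpha_2)=\frac{c_m}2.$$
This proves Proposition \ref{two points}. \qed

\subsection{End of the proof of Theorem \ref{valuative}}
The resultant has degree $e^{n-1}$ in each of its $n$ arguments, so
$$\ord\Res(f_1,\dots,f_n)=\ord\Disc F+n\,e^{n-1}w.$$
By Propositions \ref{resultant} and \ref{two points}, the left-hand side is strictly greater than $-e^n(A-w/2)$. Therefore
\begin{equation}\label{final}
\frac{\ord\Disc F}{e^{n-1}}+d\,A>(A-w)+\Big(\frac{d-1}2-(n-1)\Big)w.
\end{equation}
The right-hand side is non-negative, because $A\ge w$ and $d\ge2n-1$. Thus \eqref{normalized} is strict. \qed

\section{Periods of the form $\Omega_F$}\label{sec:periods}

It remains to prove Propositions \ref{volume period} and \ref{lower}. In both cases, we bound the Hodge norm from below by a period.

\subsection{The volume as a period}
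We prove Proposition \ref{volume period}. The real nonsingular forms of finite volume constitute a union $U_0$ of connected components of $U(\R)$, by the criterion in \ref{intro A}. For $F\in U_0$, orient $X_F(\R)$ by $\Omega_F$, and let
$$V_+(F):=\vol\{x\in\R^n:0<F(x)\le1\}=\frac1n\int_{X_F(\R)}\Omega_F.$$
We have $V(F)=V_+(F)+V_+(-F)$ and $\|\Omega_{-F}\|=\|\Omega_F\|$, so it is enough to bound $V_+$.

\subsubsection{}
We first show that $V_+(F)=\langle\gamma_F,\Omega_F\rangle$, where $\gamma_F\in\V_F^\vee$ is locally constant on $U_0$. If $d\le n$, the forms in $U_0$ are definite, and $X_F(\R)$ is a compact cycle, possibly empty, which depends continuously on $F$.

If $d>n$, the closure of $X_F(\R)$ in $\overline X_F$ is a semialgebraic chain $\Gamma_F$. Its boundary lies in the hyperplane at infinity, which is fixed pointwise by $\mu_d$. If $\zeta$ generates $\mu_d$, then $\Gamma_F-\zeta_*\Gamma_F$ is a cycle, and the period of the holomorphic form $\Omega_F$ over it is $n(1-\zeta^n)V_+(F)$. Here $\zeta^n\ne1$. Locally on $U(\R)$, the family $(\overline X_F)$ has a smooth trivialization which is equivariant under the finite group generated by $\mu_d$ and complex conjugation. Such a trivialization preserves the real points and the divisor at infinity. So the class of our cycle is locally constant.

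\subsubsection{}
The inequality to be proved is invariant under $GL_n(\R)$. By Proposition \ref{compact}, we may assume that $F\in\cK$. By compactness, we may then work in a small semialgebraic neighborhood of a real point of $\rho^{-1}(\cK)$, with the notation of Theorem \ref{schmid}.

The part of $U_0$ in this neighborhood is a finite union of connected semialgebraic sets, each contained in a sector where the arguments of the $t_i$ range over intervals of length at most $\pi$. On each of these sets, $\gamma_F$ is the restriction of a single flat section. By Theorem \ref{schmid} (1), we get $V_+(F)\ll\cL^\kappa\|\Omega_F\|$. Since every $t_i$ divides $\Disc$, the function $\cL$ is bounded by a constant times a power of $1-\log\Delta(F)$. \qed

\subsection{A period which does not vanish on the discriminant}
We prove Proposition \ref{lower}. If $(n,d)=(2,3)$, then $M$ is a point and the assertion follows from \eqref{covariance}. In all other cases, the form
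$$F_*:=x_n^{d-2}\,(x_n^2-x_1^2-\dots-x_{n-1}^2)$$
is singular.

\subsubsection{}
For $\theta\in[0,1]$, let $u(\theta):=1-\exp(2\pi i\theta)$. This loop lies in the closed right half-plane, on which we use the principal square root. The map
$$[0,1]\times S^{n-2}\longrightarrow\C^n,\qquad(\theta,y)\longmapsto\exp(-2\pi i\theta/d)\,\big(\sqrt{u(\theta)}\,y,\,1\big)$$
takes its values in the hypersurface $F_*=1$. It contracts each end to a point, so it defines a compact cycle $\Gamma$ of dimension $n-1$.

Let $a:=(n-1)/2$ and $c:=n/d$. Up to a non-zero factor, $\int_\Gamma\omega$ is the integral
$$\oint u^{a-1}(1-u)^{-c}\,\dd u=2\pi i\,\exp(-\pi ic)\,\frac{\Gamma(a)}{\Gamma(c)\,\Gamma(a+1-c)}$$
along this loop. The formula is Euler's beta integral when $c<1$, and both sides are entire functions of $c$. The value is non-zero, since $a$, $c$ and $a+1-c$ are positive.

For $F$ close to $F_*$, the map $x\mapsto F(x)^{-1/d}x$ sends $\Gamma$ to a cycle in the hypersurface $F=1$. When $F\in U$, these cycles define a flat section of $\V^\vee$. Its value on $\Omega_F$ is $\int_\Gamma F^{-n/d}\omega$, which stays bounded away from zero.

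\subsubsection{}
Apply Theorem \ref{schmid} to the complement $W$ in $S$ of the singular locus of the discriminant hypersurface. The boundary divisor $D$ is irreducible, so there is a single exponent $\nu$. Near a point of $D$ close to $F_*$, the period above and Theorem \ref{schmid} (1) give $\|\Omega_F\|\gg\cL^{-\kappa}$. Hence $\nu\le0$.

For $\eta>0$, the function
$$-\log\|\Omega_F\|+\eta\log|\Disc F|$$
is plurisubharmonic on $U$ by Theorem \ref{griffiths}. Since $\nu\le0$, it tends to $-\infty$ along $D$. It therefore extends to a plurisubharmonic function on $W$, and then on $S$, because $S\smallsetminus W$ has codimension at least $2$. In particular it is bounded above on $\cK$.

This proves the inequality of Proposition \ref{lower} on $\cK\cap U$. The general case follows from \eqref{covariance} and Proposition \ref{compact}. \qed

\end{document}
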